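\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\X}{\mathbf X}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ran}{Ran}

\title[Length spectrum and local symmetry]{The length spectrum detects
locally symmetric metrics}
\author{Claude}
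\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed negatively curved manifold with the same unmarked
length spectrum as a rank one locally symmetric space of equal dimension is
locally isometric to that space. No pinching, proximity or topological
assumption is made. The proof compares two counts of zeros of the Ruelle zeta
function. The quantum-classical correspondence places as many zeros as there
are Laplace eigenvalues on the line at half the topological entropy. On the
other hand, we show for every contact Anosov flow that the resonances to the
right of half the Liouville entropy are sparser by a power. The two entropies
must therefore agree, and entropy rigidity applies.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\geq2$ and
negative sectional curvature, and let $\varphi_t$ be its geodesic flow on the
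unit sphere bundle $SM$. The \emph{length spectrum} of $M$ is the list of the
periods $L_\gamma$ of the primitive closed orbits $\gamma$, repeated with
multiplicity. It carries the same information as the \emph{Ruelle zeta
function}
\[
 \zeta(s):=\prod_\gamma\big(1-e^{-sL_\gamma}\big).
\]
The product converges for $\Re s>h$, where $h$ is the topological entropy of
$\varphi_t$, and it extends meromorphically to $\C$ \cite{GLP13,DZ16}. Its
zeros and poles are \emph{Ruelle resonances} of the flow acting on
differential forms. We write $\chi\leq h$ for the entropy of the Liouville
measure.

If each length is labelled by its free homotopy class, one obtains the marked
length spectrum. It determines negatively curved surfaces \cite{Ot90,Cr90},
locally symmetric metrics \cite{Ha99,BCG95}, and general negatively curved
metrics locally \cite{GL19}. Much less is known without the labels. There are
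non-isometric hyperbolic manifolds with the same length spectrum
\cite{Vi80,Su85}. Among hyperbolic surfaces the ambiguity is finite
\cite{McK72} and generically absent \cite{Wo79}. In variable curvature there
are no nontrivial deformations with constant length spectrum
\cite{GK80,CS98}, and the length spectrum of a surface determines its genus
\cite{DZ17}.

\textbf{Unmarked length rigidity.}
These results leave a basic question open: can a metric of variable negative
curvature have the length spectrum of a hyperbolic metric? For the Laplace
spectrum of a surface, the heat invariants show that this cannot happen. For
the length spectrum we know of no earlier answer, even for surfaces. Our main
result settles the question in all dimensions and for all rank one models.

\begin{thm}\label{thm:main}
Let $M$ and $M_0$ be closed connected negatively curved Riemannian manifolds
of the same dimension, and let $M_0$ be locally symmetric. If $M$ and $M_0$
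have the same length spectrum, then $M$ is locally isometric to $M_0$ and
$\vol(M)=\vol(M_0)$.
\end{thm}

In particular, a generic hyperbolic surface is determined by its length
spectrum among all oriented negatively curved surfaces
(Corollary~\ref{cor:finite}). It is enough that the counting functions of the
two spectra agree up to an error $O(e^{\vartheta L})$ with $\vartheta<h/2$
(Theorem~\ref{thm:approx}).

What we prove directly is that $M$ satisfies $\chi=h$. For surfaces, Katok's
theorem \cite{Ka82} then gives constant curvature. For $d\geq3$ we conclude
with Katok's entropy conjecture, which is proved in the recent preprint
\cite{OAI26}; near real and complex hyperbolic metrics it had been obtained by
Humbert \cite{Hu24}. The preprint \cite{OAI26} enters only in this last step.
The equality of the entropies rests on the following results.

\textbf{The correspondence for the zeta function (Theorem~\ref{thm:qcc}).}
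Our starting point is the quantum-classical correspondence of Guillarmou,
Hilgert and Weich \cite{GHW21}, which extends \cite{DFG15} to all rank one
spaces. It identifies the resonant states that are constant on unstable leaves
with Laplace eigenfunctions. Multiplying these states by the stable volume
form, we see that $\zeta$ has $\asymp T^d$ zeros of height at most $T$ on the
line $\Re s=h/2$. This fact can also be derived from Selberg zeta functions
\cite{Fr86,BO95}. What matters here is that both the line and the number of
zeros on it are inherited by any manifold with the same length spectrum.

\textbf{A density estimate (Theorem~\ref{thm:density}).}
In \cite{GHW21} the correspondence is used to show that a typical first band
resonance is distributed according to the Liouville measure. We prove that in
variable curvature the Liouville measure still controls the bulk of the
resonances: for $\sigma>\chi/2$, only $O(T^{d-\kappa})$ of those of height at
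most $T$ have real part at least $\sigma$, with $\kappa>0$. The estimate holds
for all contact Anosov flows. The general bound for such flows is $O(T^d)$
\cite{DDZ14}, and the resonance free regions of \cite{Ts10,NZ15} depend on
extremal rather than typical expansion rates. The closest work is the band
theory of Faure and Tsujii \cite{FT13,FT24}, which gives a Weyl law for
isolated bands. Concentration of the first band near its average is stated in
\cite{FT13} and proved for prequantum maps in \cite{FT15}. For sufficiently
pinched metrics these results should give another route to $\chi=h$, though we
have not seen this recorded. Our estimate needs no band gap and saves a power.
The use of the ergodic theorem and of large deviations to count eigenvalues
comes from the work of Sj\"ostrand \cite{Sj00} and Anantharaman \cite{An10} on
damped waves; see also \cite{Na14}.

\textbf{A converse to the correspondence (Theorem~\ref{thm:dichotomy}).}
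The two results above yield a dichotomy. Either $M$ is locally symmetric, or
$\zeta$ has only $O(T^{d-\kappa})$ zeros and poles of height at most $T$ on
and to the right of the line $\Re s=h/2$. Hence the correspondence of
Theorem~\ref{thm:qcc} holds for locally symmetric metrics and for no others.

Let us also indicate the limits of the method. It uses multiplicities, and it
gives only upper bounds for the number of resonances in variable curvature.
For the latter reason it does not exclude that a manifold of \emph{larger}
dimension has the length spectrum of $M_0$. It also does not settle the
corresponding problem for the Laplace spectrum, for which a local result is
due to Sharafutdinov \cite{Sh09}.

\section{Ruelle resonances}\label{sec:res}

This section collects the known facts on resonances and entropy that we need.
Let $\mc M$ be a closed connected manifold of dimension $2n+1$ with a contact
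form $\alpha$. Suppose that the flow $\varphi_t$ of the Reeb field $X$ is
Anosov. Thus $T\mc M=\R X\oplus E_u\oplus E_s$ with $\dim E_u=\dim E_s=n$, and
for some $\lambda>0$
\[
 \|d\varphi_t|_{E_s}\|+\|d\varphi_{-t}|_{E_u}\|\leq Ce^{-\lambda t},
 \qquad t\geq0 .
\]
Geodesic flows correspond to $\mc M=SM$ and $n=d-1$. Let $E_u^*$ and $E_s^*$
be the annihilators of $\R X\oplus E_u$ and $\R X\oplus E_s$, and let
$\mathfrak o$ be the flat orientation line bundle of $E_s$. We put
\[
 \mc E^k:=\Lambda^k(E_u^*\oplus E_s^*)\otimes\mathfrak o\otimes\C,\qquad
 \mc E:=\bigoplus_{k=0}^{2n}\mc E^k .
\]
These are smooth bundles, since they consist of the twisted forms annihilated
by $\iota_X$. Let $\X$ be the Lie derivative along $X$. The \emph{generalized
resonant states} at $s\in\C$ are the elements of
\[
 \Res^k(s):=\{u\in\mc D'(\mc M;\mc E^k)\mid \WF(u)\subset E_u^*,\
 (\X+s)^lu=0\text{ for some }l\}.
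\]
Write $m_k(s):=\dim\Res^k(s)$ and $m(s):=\sum_km_k(s)$. We call $s$ a
\emph{resonance} if $m(s)>0$.

\begin{prop}\label{prop:res}
\begin{enumerate}
\item We have $m(\bar s)=m(s)<\infty$. The resonances form a closed discrete
set, and their real parts are bounded above.
\item For each $\sigma\in\R$ there is $N_0\geq0$ such that $\Res^k(s)$ lies in
the Sobolev space $H^{-N_0}$ whenever $\Re s\geq\sigma$.
\item The function $\zeta$ is meromorphic on $\C$, and
$\ord_s\zeta=\sum_k(-1)^{k+n}m_k(s)$.
\end{enumerate}
\end{prop}

\begin{proof}
See \cite{FS11,DZ16}, and \cite[Lemma 2.2]{DZ17} for the description by
wavefront sets. The twist by $\mathfrak o$ is treated in \cite{BS21}.
\end{proof}

Fix a smooth metric on $\mc M$ and set $J_t(x):=\|\Lambda^nd\varphi_t(x)\|$
for $t\geq0$. The singular values of $d\varphi_t$ are bounded below on $E_u$
and bounded above on $E_s$, and $d\alpha$ pairs these two bundles. Hence
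\[
 J_t\asymp|\det d\varphi_t|_{E_u}|\asymp|\det d\varphi_t|_{E_s}|^{-1},
\]
uniformly in $t\geq0$. Define $\Phi_t(x):\mc E_x\to\mc E_{\varphi_t(x)}$ by
$(e^{-t\X}u)(\varphi_t(x))=\Phi_t(x)u(x)$. This map is induced by the inverse
transpose of $d\varphi_t$, which expands $E_u^*$ with determinant
$\asymp J_t$ and contracts $E_s^*$. Therefore
\begin{equation}\label{eq:fibre}
 \|\Phi_t(x)\|\leq CJ_t(x),\qquad t\geq0 .
\end{equation}

Let $\mu$ be the probability measure proportional to
$\alpha\wedge(d\alpha)^n$. Let $\chi>0$ be its entropy and $h\geq\chi$ the
topological entropy. Let $\pi(L)$ be the number of primitive closed orbits of
period at most $L$.

\begin{prop}\label{prop:ld}
We have $L^{-1}\log\pi(L)\to h$ as $L\to\infty$. For each $\eps>0$ there are
$c,C>0$ such that
\begin{equation}\label{eq:ld}
 \mu\{x\mid J_t(x)\geq e^{(\chi+\eps)t}\}\leq Ce^{-ct},\qquad t\geq0 .
\end{equation}
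\end{prop}

\begin{proof}
The first statement is the theorem of Margulis and Bowen \cite{FH19}. Up to a
bounded error, $\log J_t$ is the Birkhoff integral of a H\"older function,
whose $\mu$-average is $\chi$ by Pesin's formula. So \eqref{eq:ld} is the
large deviation upper bound for the SRB measure $\mu$ \cite{Ki90,Wad96}.
\end{proof}

\begin{prop}[{\cite{Ka82} for $d=2$, \cite{OAI26} for $d\geq3$}]
\label{prop:katok}
The geodesic flow of a closed connected manifold of negative sectional
curvature satisfies $\chi=h$ if and only if the metric is locally symmetric.
\end{prop}

\section{Quantum-classical correspondence}\label{sec:qcc}

\subsection{Rank one locally symmetric spaces}
Let $M$ be closed, connected, negatively curved and locally symmetric, of
dimension $d=n+1$. The bundles $E_u$ and $E_s$ are then smooth. The positive
Lyapunov exponents are $\lambda$ and $2\lambda$, with multiplicities $n-q>0$
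and $q$. Here $q=0,1,3,7$ in the real, complex, quaternionic and octonionic
case, and $q=7$ forces $n=15$. The triple $(n,q,\lambda)$ determines the
universal cover, and
\begin{equation}\label{eq:scal}
 \chi=h=\lambda(n+q),\qquad \Scal=-\lambda^2d\,(n+3q).
\end{equation}
Let $\Delta\geq0$ be the Laplacian of $M$. In the next two propositions
$M=\Gamma\backslash G/K$, with $G$ the identity component of the isometry
group of the universal cover. Then $SM=\Gamma\backslash G/K_0$ with $K_0$
compact.

\begin{prop}[{\cite[Theorems 2 and 3]{GHW21}}]\label{prop:ghw}
Let $s\in\C\setminus\R$. Consider the space of all $u\in\mc D'(SM)$ that are
annihilated by the smooth sections of $E_u$ and by some power of $X+s-h$.
Integration over the fibres of $SM\to M$ maps this space bijectively onto
$\ker(\Delta-s(h-s))$.
\end{prop}

In the notation of \cite{GHW21} we have $\rho=h/2$, and the spectral parameter
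is $s-h/2$. It is not real, so it is neither zero nor exceptional.

\begin{prop}[\cite{KW21}]\label{prop:kw}
Let $\mc V\to SM$ be the bundle associated with a finite-dimensional unitary
representation of $K_0$, with its canonical connection $\nabla$. Suppose that
$0\neq u\in\mc D'(SM;\mc V)$ satisfies $\WF(u)\subset E_u^*$ and
$(\nabla_X+z)^lu=0$ for some $l$ and some $z\notin\R$. Then
$\Re z\in-h/2-\lambda\N_0$.
\end{prop}

\subsection{Zeros on the critical line}

\begin{thm}\label{thm:qcc}
Let $M$ be closed, connected, negatively curved and locally symmetric. For all
$s\in\C\setminus\R$ with $\Re s>h/2-\lambda$,
\begin{equation}\label{eq:qcc}
 \ord_s\zeta=\dim\ker\big(\Delta-s(h-s)\big).
\end{equation}
\end{thm}

\begin{proof}
Suppose first that $M=\Gamma\backslash G/K$ as above. The root space
decomposition splits each $\mc E^k$ into associated bundles on which
$\X=\nabla_X-w$ for a constant $w$. On $E_u^*$ the values of $w$ are $\lambda$
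and $2\lambda$, and on $E_s^*$ they are $-\lambda$ and $-2\lambda$. So $w=h$
on the line $\Lambda^nE_u^*\otimes\mathfrak o$, and $w\leq h-\lambda$ on every
other summand of $\mc E$. On these other summands $\Re(s-w)>-h/2$, so by
Proposition~\ref{prop:kw} they carry no generalized resonant state at $s$.

The line $\Lambda^nE_u^*\otimes\mathfrak o$ is trivialized by the stable
volume density, which is parallel. By Proposition~\ref{prop:res}(3),
$\ord_s\zeta$ is thus the dimension of the space of scalar distributions $u$
that satisfy $\WF(u)\subset E_u^*$ and are annihilated by a power of $X+s-h$.

For such $u$, the $E_s^*$-component of $du$ is a generalized resonant state at
$s-h$, because the splitting is smooth and flow invariant. On $E_s^*$ we have
$\Re(s-h-w)>-h/2$, so this component vanishes by Proposition~\ref{prop:kw}.
This says that $u$ is annihilated by the sections of $E_u$. Conversely, the
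distributions in Proposition~\ref{prop:ghw} have wavefront set in $E_u^*$ by
ellipticity. Now \eqref{eq:qcc} follows from Proposition~\ref{prop:ghw}.

A general $M$ has a finite normal cover of the above form. The bijections just
used commute with the deck group, and we pass to invariant elements.
\end{proof}

\begin{cor}\label{cor:model}
Let $M$ and $M'$ be as in Theorem~\ref{thm:qcc}, with the same entropy $h$.
If their zeta functions have the same order at each point of the line
$\Re s=h/2$, then $M$ and $M'$ are locally isometric and have the same volume.
\end{cor}

\begin{proof}
By \eqref{eq:qcc} the two Laplace spectra agree above $h^2/4$, so the heat
traces differ by $O(1)$ as $t\to0$. The expansion
\[
 \operatorname{tr}e^{-t\Delta}=(4\pi t)^{-d/2}\vol(M)
 \big(1+\tfrac16t\Scal+O(t^2)\big)
\]
shows that the dimensions and volumes agree, and for $d\geq3$ so do the scalar
curvatures. If $d=2$, then $q=q'=0$. If $d\geq3$, then \eqref{eq:scal} gives
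$(n+3q)(n+q')^2=(n+3q')(n+q)^2$, that is,
\[
 (q-q')\big(n^2-n(q+q')-3qq'\big)=0 .
\]
Suppose that $q<q'$. For $q=0$ the second factor is $n(n-q')>0$. For
$(q,q')=(1,3)$ it is $n^2-4n-9$, which has no integer root. For $q'=7$ we have
$n=15$, and it equals $120-36q\neq0$. Hence $q=q'$, and $h=\lambda(n+q)$
determines $\lambda$.
\end{proof}

\section{A density estimate for Ruelle resonances}\label{sec:density}

We return to a general contact Anosov flow in dimension $2n+1$.

\begin{thm}\label{thm:density}
For every $\sigma>\chi/2$ there are $\kappa\in(0,1)$ and $C>0$ such that for
all $T\in\R$
\[
 \sum_{\Re s\geq\sigma,\ |\Im s-T|\leq1}m(s)\leq C(1+|T|)^{n-\kappa}.
\]
\end{thm}

By Theorem~\ref{thm:qcc} and Weyl's law, the conclusion can fail for
$\sigma=\chi/2$.

We write the flow over a time $t\asymp\log T$ as a matrix in a frame of wave
packets of size $T^{-1/2}$. Such packets are used for contact flows in
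\cite{Ts10,FT24}. A weight built from cones, in the manner of \cite{BT07},
makes the matrix small outside one finite block. Hadamard's inequality bounds
the resulting determinant, and Jensen's formula counts its zeros. No
regularity of $E_u$ and $E_s$ beyond continuity is used in these steps.

\subsection{Transfer operators on cross sections}
Let $\B_r\subset\R^{2n}$ be the open ball of radius $r$. Fix a small
$\eps_0>0$ and finitely many charts $(y,z)\in\B_4\times(-4\eps_0,4\eps_0)$ in
which $X=\partial_z$, such that the sets $\{|y|<1,\ |z|<\eps_0\}$ cover
$\mc M$. Let $(\theta_i)$ be a partition of unity subordinate to this cover.
Put $\Sigma_i:=\{|y|<3,\ z=0\}\simeq\B_3$ and $\Sigma:=\bigsqcup_i\Sigma_i$.

In the $i$-th chart $\alpha=dz+\beta_i$, where $\beta_i$ is a one-form in $y$
alone. We trivialize $\mc E\simeq\C^{4^n}$ there so that $\X=\partial_z$. The
projections of $E_u$ and $E_s$ along $\partial_z$ do not depend on $z$. We
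denote them by $E_u(y),E_s(y)\subset\R^{2n}$. They are continuous and
uniformly transverse on $\Sigma$.

Let $t\geq1$. Let $O_{ij}$ be the set of $y\in\Sigma_i$ for which
$\varphi_r(y,0)\in\Sigma_j$ for some $r$ with $|r-t|<2\eps_0$. Since the
charts extend to $|z|<4\eps_0$, the time $r=r_{ij}(y)$ is unique, and the
Poincar\'e map $f=f_{ij}$ given by $\varphi_r(y,0)=(f(y),0)$ is injective. It
is a diffeomorphism from $O_{ij}$ onto an open subset of $\Sigma_j$. The
invariance of $\alpha$ gives
\begin{equation}\label{eq:contact}
 f^*\beta_j=\beta_i+dr .
\end{equation}
In particular $f$ preserves the symplectic forms $d\beta_i$. Its differential
respects the splitting, and uniformly in $t$
\begin{equation}\label{eq:hyp}
 \|df|_{E_s}\|+\|df^{-1}|_{E_u}\|\leq Ce^{-\lambda t},\qquad
 |\det df|\asymp1,\qquad|\det df|_{E_u}|\asymp J_t .
\end{equation}
On $O_{ij}$ put $\theta_{ij}(y):=\theta_i(y,r(y)-t)$ and
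$\Phi_{ij}(y):=\Phi_{r(y)}(y,0)$. For every $l$, the derivatives of order at
most $l$ of $f$, $f^{-1}$, $r$, $\theta_{ij}$ and $\Phi_{ij}$ are
$O(e^{C(l)t})$. Define $\mc L_s$ on $\mc D'(\Sigma;\C^{4^n})$ by
\[
 (\mc L_sU)_j:=\sum_i\big(\theta_{ij}\,e^{-sr_{ij}}\,\Phi_{ij}\,U_i\big)
 \circ f_{ij}^{-1},
\]
each term being extended by zero. This is legitimate because
$\theta_{ij}\circ f_{ij}^{-1}$ extends by zero to the smooth function
$\theta_i\circ\varphi_{-t}$ on $\Sigma_j$, whose support lies in
$f_{ij}(O_{ij})$. Note that $\mc L_sU$ depends only on the restrictions of the
$U_i$ to $\B_1$.

Fix $C_1>0$ with $\|d\varphi_{\pm t}\|^{2n}\leq Ce^{C_1t}$. Then
$J_t\leq Ce^{C_1t}$. For $\Re s$ in a bounded set, \eqref{eq:fibre} and
\eqref{eq:hyp} give
\begin{equation}\label{eq:L2}
 \|\mc L_s\|_{L^2\to L^2}\leq Ce^{(C_1-\Re s)t}.
\end{equation}

\begin{lem}\label{lem:chain}
Let $u_0,\dots,u_{l-1}$ be generalized resonant states at $s_0$, with
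$(\X+s_0)u_0=0$ and $(\X+s_0)u_k=u_{k-1}$ for $k\geq1$. Let
$\Re s_0\geq\sigma$, and take $N_0$ from Proposition~\ref{prop:res}. Then the
restrictions $U_k:=u_k|_\Sigma$ lie in $H^{-N_0}_{\rm loc}$, and
$\WF(U_k)\subset\{(y,\eta)\mid\eta|_{E_u(y)}=0\}$. If
$U(s):=\sum_k(s_0-s)^kU_k$, then $(I-\mc L_s)U(s)$ vanishes to order at least
$l$ at $s_0$.
\end{lem}

\begin{proof}
In a chart, $u_k$ is $e^{-s_0z}$ times a polynomial in $z$ whose coefficients
are distributions in $y$. These coefficients are obtained by integrating $u_k$
against test functions of $z$. This gives the first two claims.

The sum $u(s):=\sum_k(s_0-s)^ku_k$ satisfies
$(\X+s)u(s)=-(s_0-s)^lu_{l-1}$. Modulo $(s-s_0)^l$ we therefore have
$u(s)=e^{-sz}U(s)$ in each chart, and also
\[
 u(s)=e^{-st}\sum_ie^{-t\X}\big(\theta_iu(s)\big).
\]
Insert the first identity into the second and restrict to $\Sigma_j$.
\end{proof}

\subsection{Wave packets}
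We now fix the parameters, in the following order. Write
$\sigma=\chi/2+3\eps$, and let $c$ be the rate in \eqref{eq:ld}. Choose
$\sigma_1>C_1+1$ so large that it exceeds $\sigma$ and the real parts of all
resonances, and that $(\sigma_1-\sigma)^2+1<(\sigma_1-\sigma+\eps/2)^2$. Put
\[
 \Omega_T:=\{s\mid|s-\sigma_1-iT|\leq\sigma_1-\sigma+\eps\}.
\]
On this disc $\Re s\geq\chi/2+2\eps$, and $s-iT$ is bounded. Next set
\[
 \delta:=\frac{\min(\eps,c,\lambda,1)}{4n+2},
\]
choose an integer $p>\max(N_0+n,\,2C_1/\delta)$, and put $N:=3p+4n$. Finally,
for large $T>0$ let
\[
 \varrho:=T^{-1/2},\qquad t:=c_0\log T,\qquad R:=e^{\delta t}.
\]
Finitely many errors of size $O(\varrho e^{Ct})$ occur below, with $C$
depending only on the parameters already chosen. We take $c_0\in(0,1)$ so
small that all of them are $O(e^{-\lambda t})$. Implicit constants are
independent of $T$, except in the proof of Lemma~\ref{lem:zeros}.

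Take a real $\psi\in C_c^\infty((-1,1)^{2n})$ with
$\sum_{k\in\Z^{2n}}\psi(w-k)^2=1$. An index $a=(i,y_a)$ consists of a chart
and a point $y_a\in\varrho\Z^{2n}\cap\B_2$. Its cube is
$Q_a:=y_a+\varrho[-1,1]^{2n}\subset\Sigma_i$. There are $O(T^n)$ cubes. The
function $J_t$ is bounded below and has Lipschitz constant $O(e^{Ct})$, so
\begin{equation}\label{eq:distortion}
 J_t\asymp J_a:=J_t(y_a,0)\quad\text{on }Q_a\times(-2\eps_0,2\eps_0).
\end{equation}
For $\nu\in\Z^{2n}$ and $y=y_a+\varrho w\in\Sigma_i$ define
\[
 e_{a,\nu}(y):=(2\pi\varrho)^{-n}\psi(w)
 \exp\big(i\nu\cdot w-iT\beta_i(y_a)\cdot(y-y_a)\big).
\]
Thus $\nu$ measures the deviation of the frequency from $-T\alpha$. Put
$(\mc WU)_{a,\nu}:=\langle U,e_{a,\nu}\rangle\in\C^{4^n}$. Fourier series show
that $\mc W^*\mc W$ is multiplication by $\sum_a\psi((y-y_a)/\varrho)^2$, also
on distributions. Hence $\|\mc W\|_{L^2\to\ell^2}\leq1$, and
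$\mc W^*\mc WU=U$ on each $\B_1$. We study the matrix
\[
 \mc A_s:=\mc W\mc L_s\mc W^* .
\]

Let $|\nu|_{\rm s}$ and $|\nu|_{\rm u}$ be the norms of the restrictions of
the covector $\nu$ to $E_s(y_a)$ and $E_u(y_a)$. Then
$|\nu|\asymp\max(|\nu|_{\rm s},|\nu|_{\rm u})$. Define the \emph{level}
$\ell(a,\nu)\in\Z$ to be $0$ if $|\nu|<R$. If $R^k\leq|\nu|<R^{k+1}$ with
$k\geq1$, put
\[
 \ell(a,\nu):=\begin{cases}
 \phantom{-}k&\text{if }|\nu|_{\rm s}\geq|\nu|_{\rm u},\\
 -k&\text{if }|\nu|_{\rm s}<|\nu|_{\rm u}.\end{cases}
\]
Let $\mc H$ be the Hilbert space of sequences with norm
\[
 \|v\|_{\mc H}^2:=\sum_{a,\nu}R^{-2p\,\ell(a,\nu)}|v_{a,\nu}|^2 .
\]
Let $P$ be the orthogonal projection onto level $0$. Its range has the
standard orthonormal basis, with $O(R^{2n})$ vectors for each cube.

\begin{prop}\label{prop:blocks}
For $T$ large and $s\in\Omega_T$ the following hold.
\begin{enumerate}
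\item The operator $\mc B_s:=\mc A_s-P\mc A_sP$ has norm at most $1/2$ on
$\mc H$.
\item If $e$ is a standard basis vector of $\Ran P$ belonging to the cube $a$,
then
\[
 \|P\mc A_se\|\leq CR^nJ_a^{1/2}e^{-t\Re s}.
\]
\end{enumerate}
\end{prop}

We first deduce Theorem~\ref{thm:density} from this proposition, and prove the
proposition in Section~\ref{sec:matrix}.

\subsection{A finite determinant}
The entries of $\mc B_s$ are holomorphic and its norm is bounded, so $\mc B_s$
is holomorphic in the interior of $\Omega_T$. We have
\[
 I-\mc A_s=(I-\mc B_s)(I-\mc K_s),\qquad
 \mc K_s:=(I-\mc B_s)^{-1}P\mc A_sP .
\]
Define the holomorphic function
$D(s):=\det\big((I-P\mc K_s)|_{\Ran P}\big)$.

\begin{lem}\label{lem:zeros}
If $s_0$ lies in the interior of $\Omega_T$ and $\Re s_0\geq\sigma$, then $D$
vanishes at $s_0$ to order at least $m(s_0)$.
\end{lem}

\begin{proof}
Here $T$ is fixed and large. Let $U$ be the restriction to $\Sigma$ of a
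generalized resonant state at $s_0$. We check that $\mc WU\in\mc H$. Up to a
constant and a phase, $(\mc WU)_{a,\nu}$ is the Fourier transform of
$\psi((\cdot-y_a)/\varrho)U$ at the point $\nu/\varrho-T\beta_i(y_a)$. By
Lemma~\ref{lem:chain} it is $O(\langle\nu\rangle^{N_0})$. On positive levels
$R^{-p\ell}\leq(R/|\nu|)^p$, and $p>N_0+n$, so these levels contribute a
finite amount to the norm. By the same lemma and the continuity of $E_u$, the
wavefront set of $U$ over $Q_a$ lies in the cone
$|\eta|_{\rm u}\leq\frac12|\eta|_{\rm s}$. So the coefficients on negative
levels decay faster than any power of $|\nu|$, and $\mc WU\in\mc H$. Truncating
the Fourier series, which converge in $\mc D'$, we obtain
$\mc A_s\mc WU=\mc W\mc L_sU$.

Choose a Jordan basis of $\bigoplus_k\Res^k(s_0)$, with chains of lengths
$l_1,\dots,l_J$. Lemma~\ref{lem:chain} gives $\mc H$-valued polynomials
$v_j(s)=\mc WU^{(j)}(s)$ such that $(I-\mc A_s)v_j(s)$ vanishes to order $l_j$
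at $s_0$. The same is then true of $(I-\mc K_s)v_j(s)$ and, as
$\mc K_s=\mc K_sP$, of $(I-P\mc K_s)Pv_j(s)$.

A solution of $(\X+s_0)u=0$ whose restriction to $\Sigma$ vanishes on each
$\B_1$ is zero. Hence the $v_j(s_0)$ are linearly independent. Since
$v_j(s_0)=\mc K_{s_0}Pv_j(s_0)$, so are the $Pv_j(s_0)$. Complete the
$Pv_j(s)$ by constant vectors to a basis of $\Ran P$ for $s$ near $s_0$. In
this basis the $j$-th column of $I-P\mc K_s$ is divisible by $(s-s_0)^{l_j}$.
So $D$ vanishes to order at least $\sum_jl_j=m(s_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
By Proposition~\ref{prop:res}(1) we may assume that $T$ is large and positive.
Hadamard's inequality and Proposition~\ref{prop:blocks}(1) give
\begin{equation}\label{eq:hadamard}
 \log|D(s)|\leq\sum_e\log\big(1+2\|P\mc A_se\|\big),
\end{equation}
where $e$ runs over the standard basis of $\Ran P$.

Call a cube $a$ \emph{typical} if $J_a\leq e^{(\chi+2\eps)t}$. Since
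$\Re s\geq\chi/2+2\eps$ on $\Omega_T$, Proposition~\ref{prop:blocks}(2) shows
that each term of \eqref{eq:hadamard} belonging to a typical cube is
$O(R^ne^{-\eps t})$. Every other term is $O(t)$ by \eqref{eq:L2}. If $a$ is not
typical, then \eqref{eq:distortion} gives $J_t\geq e^{(\chi+\eps)t}$ on
$Q_a\times(-\eps_0,\eps_0)$. These sets have measure $\asymp T^{-n}$ and
bounded overlap. So by \eqref{eq:ld} only $O(T^ne^{-ct})$ cubes are not
typical. By the choice of $\delta$,
\[
 \log|D(s)|\leq CT^nR^{2n}\big(R^ne^{-\eps t}+te^{-ct}\big)
 \leq CT^ne^{-\delta t},\qquad s\in\Omega_T .
\]

At the centre $s_1:=\sigma_1+iT$, \eqref{eq:L2} gives
$\|\mc K_{s_1}\|\leq Ce^{-t}\leq1/2$. Therefore
\[
 \log|D(s_1)|\geq-2\|\mc K_{s_1}\|\dim\Ran P\geq-CT^nR^{2n}e^{-t}
 \geq-CT^ne^{-\delta t}.
\]
By Jensen's formula, $D$ has $O(T^ne^{-\delta t})$ zeros in the disc
$|s-s_1|\leq\sigma_1-\sigma+\eps/2$. This disc contains all resonances with
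$\Re s\geq\sigma$ and $|\Im s-T|\leq1$. Lemma~\ref{lem:zeros} now gives the
theorem with $\kappa=\delta c_0$.
\end{proof}

\subsection{Matrix estimates}\label{sec:matrix}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
Call $a=(i,y_a)$ and $b=(j,y_b)$ \emph{linked} if some $y\in Q_a\cap O_{ij}$
satisfies $\theta_{ij}(y)\neq0$ and $f(y)\in Q_b$. The entry
$A=A(b,\nu';a,\nu)$ of $\mc A_s$ vanishes unless $a$ and $b$ are linked.

Suppose they are. The point $y$ satisfies $|y|<1$, $|r(y)-t|<\eps_0$ and
$|f(y)|<5/2$. So $f$ and $f^{-1}$ are defined on balls of radius $e^{-Ct}$
about $y$ and $f(y)$, and these balls contain $Q_a$ and $Q_b$. Introduce $w$
and $w'=F(w)$ by $f(y_a+\varrho w)=y_b+\varrho w'$. By the choice of $c_0$, on
$[-1,1]^{2n}$ we have
\begin{equation}\label{eq:linear}
 dF=df(y_a)+O(e^{-\lambda t}),\qquad
 d^lF=O(e^{-\lambda t})\quad(2\leq l\leq N+1).
\end{equation}
The same holds for $F^{-1}$, with $d(f^{-1})(y_b)$ in place of $df(y_a)$. By
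the choice of $C_1$, each cube is linked to $O(e^{C_1t})$ cubes, both as
source and as target.

In these variables
\begin{equation}\label{eq:entry}
 A=\int\psi(w)\psi(w')H(w)e^{i\Psi}\,dw,\qquad
 H:=(2\pi)^{-2n}|\det df|\,\theta_{ij}\,e^{-(s-iT)r}\,\Phi_{ij},
\end{equation}
with the phase
\[
 \Psi:=\nu\cdot w-\nu'\cdot w'
 -T\big(r+\varrho\,\beta_i(y_a)\cdot w-\varrho\,\beta_j(y_b)\cdot w'\big).
\]
By \eqref{eq:fibre} and \eqref{eq:distortion},
\begin{equation}\label{eq:amplitude}
 \|H\|\leq CJ_ae^{-t\Re s}\leq Ce^{C_1t}.
\end{equation}
The $w$-derivatives of $H$ of orders $1$ to $N$ are $O(\varrho e^{Ct})=O(1)$.
The contact identity \eqref{eq:contact} and $T\varrho^2=1$ give
\begin{equation}\label{eq:phase}
 d\Psi=\big(\nu+\tilde\beta_a(w)\big)\cdot dw
 -\big(\nu'+\tilde\beta_b(w')\big)\cdot dw',
\end{equation}
where $\tilde\beta_a(w):=\varrho^{-1}(\beta_i(y_a+\varrho w)-\beta_i(y_a))$
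and $\tilde\beta_b$ is defined in the same way. These functions are bounded
with all derivatives on $[-1,1]^{2n}$, uniformly in $T$.

\smallskip
\emph{Step 1: entries that do not raise the level.}
Write $\ell=\ell(a,\nu)$ and $\ell'=\ell(b,\nu')$. Assume that $\ell'\leq\ell$
and $k:=\max(|\ell|,|\ell'|)\geq1$. We claim that
\begin{equation}\label{eq:ibp}
 \|A\|\leq Ce^{C_1t}R^{-Nk}.
\end{equation}
The assumption implies that $\ell=k$ or $\ell'=-k$.

Let $\ell=k$. Then there is a unit vector $v\in E_s(y_a)$ with
$\nu\cdot v\geq R^k/C$, whereas $|\nu'|<R^{k+1}$. By \eqref{eq:hyp} and
\eqref{eq:linear} we have $\partial_v^lF=O(e^{-\lambda t})$ for
$1\leq l\leq N+1$. Since $\delta<\lambda$, also
$e^{-\lambda t}R^{k+1}=o(R^k)$ uniformly in $k$. On the support of the
integrand, \eqref{eq:phase} therefore gives
\[
 |\partial_v\Psi|\geq R^k/C,\qquad
 |\partial_v^l\Psi|\leq CR^k\quad(2\leq l\leq N+1).
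\]
The derivatives of $\psi(w)\psi(F(w))H(w)$ along $v$ of order at most $N$ are
$O(e^{C_1t})$. Integrating by parts $N$ times along $v$ proves \eqref{eq:ibp}.

Let $\ell'=-k$. We then take $w'$ as the integration variable. There is a unit
vector $v\in E_u(y_b)$ with $\nu'\cdot v\geq R^k/C$, whereas $|\nu|<R^{k+1}$.
Moreover $\partial_v^lF^{-1}=O(e^{-\lambda t})$ for $1\leq l\leq N+1$. The same
argument applies.

\smallskip
\emph{Step 2: proof of (1).}
Let $\mc A_{\ell'\ell}$ be the block of $\mc A_s$ from level $\ell$ to level
$\ell'$. Its norm on $\mc H$ is $R^{-p(\ell'-\ell)}$ times its norm on the
unweighted space $\ell^2$.

For fixed $j\geq1$, the blocks with $\ell'-\ell=j$ have mutually orthogonal
domains and mutually orthogonal ranges. By \eqref{eq:L2} their sum has norm at
most $Ce^{C_1t}R^{-pj}$ on $\mc H$. So the blocks with $\ell'>\ell$ contribute
$O(e^{C_1t}R^{-p})$ in total.

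The remaining blocks of $\mc B_s$ are those of Step 1. For each $k\geq1$ there
are at most $4k+2$ of them. Each row and each column of such a block has
$O(e^{C_1t}R^{4nk})$ nonzero entries. By \eqref{eq:ibp} and Schur's test, its
norm on $\mc H$ is at most
\[
 CR^{2pk}e^{2C_1t}R^{(4n-N)k}=Ce^{2C_1t}R^{-pk}.
\]
Summing over $k$, we get $\|\mc B_s\|\leq Ce^{(2C_1-p\delta)t}$. This tends to
$0$ by the choice of $p$.

\smallskip
\emph{Step 3: proof of (2).}
Fix $a$ and a chart $j$ that contains a cube linked to $a$. Put $L:=df(y_a)$,
and split $w=w_u+w_s$ along $E_u(y_a)\oplus E_s(y_a)$. By \eqref{eq:hyp} and
\eqref{eq:linear},
\[
 F(w)=F(0)+Lw_u+O(1)\qquad\text{on }[-1,1]^{2n}.
\]
The restriction of $L$ to $E_u(y_a)$ has determinant $\asymp J_a$, and its
singular values are bounded below. This has two consequences.

First, on the support of the integrand in \eqref{eq:entry}, the vector $Lw_u$
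stays in a ball of bounded radius. So this support has volume $O(J_a^{-1})$,
and \eqref{eq:amplitude} yields $\|A\|\leq Ce^{-t\Re s}$.

Second, $f(Q_a)$ lies within distance $O(\varrho)$ of an $n$-dimensional
ellipsoid whose semi-axes are at least $\varrho/C$ and have product
$\asymp\varrho^nJ_a$. So $a$ is linked to only $O(J_a)$ cubes.

Each of these cubes carries $O(R^{2n})$ frequencies of level $0$. Hence
$\|P\mc A_se\|^2\leq CJ_aR^{2n}e^{-2t\Re s}$.
\end{proof}

\section{Rigidity of the length spectrum}\label{sec:rigidity}

We now compare Theorems~\ref{thm:qcc} and~\ref{thm:density}. Put
\[
 \mc N(\sigma,T):=\sum_{\Re s\geq\sigma,\ |\Im s|\leq T}|\ord_s\zeta| .
\]
Proposition~\ref{prop:res}(3) gives $|\ord_s\zeta|\leq m(s)$. Summing
Theorem~\ref{thm:density} over unit windows, we find for every contact Anosov
flow and every $\sigma>\chi/2$ that
\begin{equation}\label{eq:count}
 \mc N(\sigma,T)=O(T^{n+1-\kappa})\quad\text{for some }\kappa>0 .
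\end{equation}

\begin{thm}\label{thm:dichotomy}
Let $M$ be a closed connected negatively curved manifold of dimension $d$, and
let $\omega_d$ be the volume of the unit ball in $\R^d$.
\begin{enumerate}
\item If $M$ is locally symmetric, then
$\mc N(h/2,T)\sim2(2\pi)^{-d}\omega_d\vol(M)T^d$.
\item If $M$ is not locally symmetric, then there are $\sigma<h/2$ and
$\kappa>0$ with $\mc N(\sigma,T)=O(T^{d-\kappa})$.
\end{enumerate}
In particular, \eqref{eq:qcc} holds for all $s$ with $\Re s=h/2$ and $|\Im s|$
large if and only if $M$ is locally symmetric.
\end{thm}

\begin{proof}
In case (1), Theorem~\ref{thm:qcc} shows that the non-real points counted are
the points $h/2\pm ir$, where $r>0$ and $h^2/4+r^2$ is an eigenvalue of
$\Delta$, with its multiplicity. Only finitely many real points are counted.
So the claim is Weyl's law. In case (2), Proposition~\ref{prop:katok} gives
$\chi<h$, and we apply \eqref{eq:count} with $\chi/2<\sigma<h/2$. Finally, if
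\eqref{eq:qcc} holds high on the line, then Weyl's law gives
$\mc N(h/2,T)\geq T^d/C$, which excludes case (2).
\end{proof}

The next statement contains Theorem~\ref{thm:main}. Quantities attached to
$M_0$ carry the index $0$.

\begin{thm}\label{thm:approx}
Let $M$ and $M_0$ be closed connected negatively curved manifolds with
$\dim M\leq\dim M_0$, and let $M_0$ be locally symmetric. Suppose that for
some $0<\vartheta<h_0/2$
\begin{equation}\label{eq:close}
 \int_0^\infty|\pi(L)-\pi_0(L)|\,e^{-\vartheta L}\,dL<\infty .
\end{equation}
Then $M$ is locally isometric to $M_0$ and $\vol(M)=\vol(M_0)$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:ld}, $h$ is the abscissa of convergence of
$\int_0^\infty\pi(L)e^{-sL}dL$, and likewise for $h_0$. So \eqref{eq:close}
gives $h=h_0$. For $\Re s>h$, integration by parts yields
\[
 \log\frac{\zeta(s)}{\zeta_0(s)}
 =-\int_0^\infty\big(\pi(L)-\pi_0(L)\big)\frac{s}{e^{sL}-1}\,dL .
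\]
Both counting functions vanish near $L=0$, so the integral is holomorphic for
$\Re s>\vartheta$. Hence $\zeta$ and $\zeta_0$ have the same order at every
point of this half plane, which contains the line $\Re s=h/2$.

By Theorem~\ref{thm:dichotomy}(1) for $M_0$, it follows that
$\mc N(h/2,T)\geq T^{\dim M}/C$ for large $T$. If $\chi<h$, this contradicts
\eqref{eq:count} with $\sigma=h/2$. Thus $\chi=h$, and $M$ is locally
symmetric by Proposition~\ref{prop:katok}. We conclude with
Corollary~\ref{cor:model}.
\end{proof}

\begin{rem}
Up to the equality $\chi=h$, this proof uses neither
Proposition~\ref{prop:katok} nor the fact that the flow is geodesic. So if a
contact Anosov flow in dimension at most $2\dim M_0-1$ satisfies
\eqref{eq:close}, then its contact volume is the measure of maximal entropy.
\end{rem}

\begin{cor}\label{cor:finite}
Let $M_0$ be closed, connected, negatively curved and locally symmetric, of
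dimension $d$. Let $\mc I$ be the set of isometry classes of closed connected
orientable negatively curved $d$-manifolds with the length spectrum of $M_0$.
\begin{enumerate}
\item The set $\mc I$ is finite.
\item If $d\geq3$, a member of $\mc I$ whose fundamental group is isomorphic
to $\pi_1(M_0)$ is isometric to $M_0$.
\item If $M_0$ is a generic orientable hyperbolic surface, then
$\mc I=\{M_0\}$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, all members of $\mc I$ have the universal cover and
the volume of $M_0$. Then (2) is Mostow rigidity. For $d\geq3$ there are only
finitely many closed locally symmetric manifolds with a given rank one
universal cover and a given volume, by \cite{Wan72} for $d\geq4$ and by
\cite[Chapter 6]{Th79} for $d=3$. For $d=2$, only finitely many orientable
hyperbolic surfaces share a length spectrum \cite{McK72}. Outside a proper
analytic subvariety of Teichm\"uller space, such a surface is determined among
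them by its length spectrum \cite{Wo79}. This gives (1) and (3).
\end{proof}

\end{document}
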